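\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Sg}{\mathcal S}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\newcommand{\step}[2]{\par\medskip\noindent\underline{\it Step~#1.}\ \emph{#2}\par\nopagebreak\noindent\ignorespaces}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

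\begin{document}

\title[The Ball--Evans problem in dimension four]{The Ball--Evans approximation problem in dimension four: a negative answer for every $p<4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a homeomorphism of the four-dimensional cube which belongs to $W^{1,p}$, together with its inverse, for every $p<4$, and which is not a $W^{1,p}$ limit of diffeomorphisms for any $p\geq 2$. It is the identity near the boundary, and it is smooth with positive Jacobian outside a compact null set. Counterexamples in this dimension were known for $p<2$, and relied on a change of sign of the Jacobian. The main step is to show that every homeomorphism between closed smooth $4$-manifolds can be uniformly approximated by homeomorphisms with the above Sobolev regularity. By a theorem of Donaldson and Sullivan, the analogous statement for quasiconformal maps is false.
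\end{abstract}

\maketitle

\section{Introduction}

\subsection{General overview}
By classical theorems of Rad\'o, Moise and Munkres, homeomorphisms in dimension two and three can be uniformly approximated by diffeomorphisms. In connection with the regularity of minimisers in nonlinear elasticity, Ball~\cite{Ball} asked whether Sobolev homeomorphisms admit smooth, or piecewise affine, injective approximations in the Sobolev norm. He attributed the question to Evans.

Let us fix the notation. A \emph{smooth embedding} is a $C^\infty$ diffeomorphism onto its image. For a bounded domain $\Omega\subseteq\R^n$ and $1\leq p<\infty$ we set
\begin{align*}
\Hom^p(\Omega)&=\big\{u\in W^{1,p}(\Omega;\R^n):\ u\text{ is continuous and injective}\big\}\,,\\
\Diff^p(\Omega)&=\big\{u\in W^{1,p}(\Omega;\R^n):\ u\text{ is a smooth embedding}\big\}\,.
\end{align*}
The Ball--Evans problem asks whether
\begin{equation}\label{BE}
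\Hom^p(\Omega)\subseteq \overline{\Diff^p(\Omega)}\,,
\end{equation}
the closure being taken in the norm of $W^{1,p}$. The following statement collects the main results on this question.

\begin{theorem}\label{known}
The inclusion~\eqref{BE}
\begin{itemize}
\item[(i)] holds if $n=2$ and $1\leq p<\infty$;
\item[(ii)] holds if $n=3$ and $1\leq p<\infty$;
\item[(iii)] fails on the cube if $n\geq 4$ and $1\leq p<\lfloor n/2\rfloor$.
\end{itemize}
\end{theorem}

Point~(i) is due to Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$, and to Hencl and Pratelli~\cite{HP} for $p=1$. In the plane the whole closure of the diffeomorphisms is also known, by the work of Iwaniec and Onninen~\cite{IO} and of De Philippis and Pratelli~\cite{DPP}. Point~(ii) is the content of the recent preprints~\cite{OA1,OA2}, which are not used in our proofs. Point~(iii) was proved by Hencl and Vejnar~\cite{HV} for $p=1$, and by Campbell, Hencl and Tengvall~\cite{CHT} in general.

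The maps in~(iii) cannot be approximated because their Jacobian takes both signs on sets of positive measure. Hencl and Mal\'y~\cite{HM} showed that this cannot happen when $p>\lfloor n/2\rfloor$. The survey~\cite{H} asks whether there is any counterexample with $p\geq\lfloor n/2\rfloor$ (Open problem~3), and singles out $p>n-1$ as the range in which a positive result should be easiest to obtain (Open problem~1).

\subsection{Main results}
We show that in dimension four~\eqref{BE} fails for every $2\leq p<4$, hence, in view of~(iii), for every $1\leq p<4$. The obstruction comes from gauge theory.

It has been known since the work of Donaldson and Sullivan~\cite{DS} that some homeomorphisms in dimension four cannot even be uniformly approximated by diffeomorphisms. This does not answer the Ball--Evans question. Those homeomorphisms come from Freedman's theory~\cite{F}, which provides no differentiability for them, and the results of~\cite{DS} show that in general they cannot be taken bi-Lipschitz or quasiconformal. Our first result says that they can always be taken in $W^{1,p}$ for $p<4$, together with their inverses.

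\begin{maintheorem}[Density of bi-Sobolev homeomorphisms]\label{ThA}
Let $h:X\to Y$ be a homeomorphism between smooth Riemannian $4$-manifolds without boundary, which is a local diffeomorphism outside a compact subset of an open set $U\subseteq X$. For every $\delta>0$ there is a homeomorphism $u:X\to Y$ such that
\begin{itemize}
\item[(i)] $u=h$ outside $U$, and $u$, $u^{-1}$ are uniformly $\delta$-close to $h$, $h^{-1}$;
\item[(ii)] $u$ and $u^{-1}$ belong to $W^{1,p}_{\rm loc}$ for every $p<4$;
\item[(iii)] there is a compact set $Z\subseteq U$ such that $Z$ and $u(Z)$ have measure zero and $u:X\setminus Z\to Y\setminus u(Z)$ is a $C^\infty$ diffeomorphism.
\end{itemize}
\end{maintheorem}

\begin{remark}
If $X$ is compact we can take $U=X$, and $h$ is arbitrary. Thus any two homeomorphic closed smooth $4$-manifolds are related by a homeomorphism satisfying~(ii) and~(iii). By~\cite{DS} they need not be quasiconformally homeomorphic. In all other dimensions, Sullivan's theorem~\cite{S,TV} gives bi-Lipschitz approximations.
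\end{remark}

From now on $\Q=(0,1)^4$. Theorem~\ref{ThA} leads to our second result.

\begin{maintheorem}[Failure of diffeomorphic approximation]\label{ThB}
There is a homeomorphism $u:\Q\to\Q$, equal to the identity near $\partial\Q$, with the following properties.
\begin{itemize}
\item[(i)] $u$ and $u^{-1}$ belong to $W^{1,p}(\Q;\R^4)$ for every $p<4$.
\item[(ii)] $u$ is a $C^\infty$ diffeomorphism between the complements of two compact null sets. In particular $\det Du>0$ almost everywhere, and both $u$ and $u^{-1}$ map null sets to null sets.
\item[(iii)] No sequence of smooth embeddings $\Q\to\R^4$ converges to $u$ strongly in $W^{1,2}_{\rm loc}$, or weakly in $W^{1,p}_{\rm loc}$ for some $p>2$.
\end{itemize}
\end{maintheorem}

\begin{remark}
Nothing is required in~(iii) of the images, the boundary values or the inverses of the approximating maps. Locally finite piecewise affine homeomorphisms are excluded as well, since in dimension four they are $W^{1,p}_{\rm loc}$ limits of diffeomorphisms~\cite{CDV}. The statement about weak limits also yields a Lavrentiev gap: for $2<p<4$ and $\Lambda$ large, the infimum of $\int_\Q|Dv|^p+\Lambda|v-u|^p$ over $\Diff^p(\Q)$ is strictly larger than the one over $\Hom^p(\Q)$.
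\end{remark}

The example can be inserted in an arbitrarily small cube, and so its behaviour is the typical one.

\begin{maintheorem}[Genericity of the failure]\label{ThC}
Let $\Omega\subseteq\R^4$ be a bounded domain and $2\leq p<4$. Then $\Hom^p(\Omega)\setminus\overline{\Diff^p(\Omega)}$ is open and dense in $\Hom^p(\Omega)$ for the $W^{1,p}$ norm.
\end{maintheorem}

\subsection{Other dimensions and exponents}
For $n\geq5$ there is no local obstruction to uniform approximation, but there is the global one of Kirby and Siebenmann~\cite{KS}. In Section~\ref{sec:high} we observe that, combined with Sullivan's theorem, it disproves~\eqref{BE} for all $p>n-1$ on a suitable non-contractible domain. This only requires assembling classical results. Together with Theorems~\ref{known} and~\ref{ThB}, it shows that for $n\geq 2$ and $n-1<p<n$ the inclusion~\eqref{BE} holds on all bounded domains if and only if $n\leq3$.

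We do not settle the case $n=4$, $p\geq4$: our construction uses in an essential way that $x/|x|\in W^{1,p}_{\rm loc}(\R^4)$. We also make no claim about cubes in dimension $n\geq 5$.

\subsection{Organisation of the paper and structure of the proof}
Section~\ref{sec:prel} contains some definitions and the topological results that we quote. Theorem~\ref{ThA} is proved in Section~\ref{sec:A}, and Theorems~\ref{ThB} and~\ref{ThC} in Section~\ref{sec:B}. Section~\ref{sec:high} deals with $n\geq5$.

The proof of Theorem~\ref{ThA} uses no quantitative information on $h$. There are two ways of making a finite but unknown amount of $p$-energy small. If it sits in a smooth ball of the domain, we shrink that ball by a factor $\eps$ and gain $\eps^{4-p}$. For $p<4$ the cost of doing so stays bounded as $\eps\to0$; this is the scaling familiar from cavitation~\cite{Ball2} and from the approximation of manifold-valued maps~\cite{Be}. If the energy is mapped into a smooth ball of the target, we shrink that ball and gain $\eps^p$. We use both devices at the same time.

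As in~\cite{DPP}, we take a grid in the domain and a grid in the target. We cannot expect to make $h$ smooth near the whole $3$-skeleton of either grid. However, by Quinn's transversality theorem the image of the first skeleton can be made to meet the second one along surfaces, and near these surfaces $h$ can be smoothed by three-dimensional topology (Proposition~\ref{hyper}). After this, every singular point either lies in one of finitely many disjoint smooth balls of the domain, or is mapped into one of finitely many disjoint smooth balls of the target (Proposition~\ref{balls}). We repeat the construction infinitely many times near the singular set, and shrink the balls of each generation so much as to pay for the next one.

For Theorem~\ref{ThB} we apply Theorem~\ref{ThA} to a homeomorphism found by Gompf~\cite{G1,G2}, which takes a standard $\Sp^2\times\R^2\subseteq\C^2$ onto a Stein open set. As he observed, such a set contains no homologically essential smooth sphere. Slicing then excludes approximation for $p>2$. For $p=2$ the approximating spheres may have long thin tentacles, and we deal with them by averaging over translations, in the spirit of Federer and Fleming~\cite{FF}.

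\section{Some preliminary definitions and facts}\label{sec:prel}

Throughout, $X$ and $Y$ are smooth Riemannian $4$-manifolds without boundary, which we may assume connected. We write $|E|$ for the measure of a set, $|Df|$ for the operator norm of a differential, $Jf$ for the absolute value of the Jacobian, and $B_r$ for the open ball of radius $r$ centred at the origin of $\R^4$. The Sobolev regularity of a continuous map between manifolds is understood in local coordinates.

\subsection{Singular sets and modifications}

\begin{defin}[Singular set]
Let $h$ be a homeomorphism between smooth manifolds. Its \emph{singular set} $\Sg_h$ is the closed set of the points having no neighbourhood on which $h$ is a smooth embedding. We call $h$ \emph{admissible} if $\Sg_h$ is compact, and we set
\[
\Gamma_h=\big\{(x,h(x)):\ x\in\Sg_h\big\}\,.
\]
\end{defin}

\begin{defin}[Modification]
Let $h:X\to Y$ be admissible, $U\supseteq\Sg_h$ open and $\delta>0$. A homeomorphism $g:X\to Y$ is a \emph{$(U,\delta)$-modification} of $h$ if $g=h$ outside a compact subset of $U$ and
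\[
d(g,h):=\sup_X\dist(g,h)+\sup_Y\dist(g^{-1},h^{-1})<\delta\,.
\]
We say that $h$ \emph{can be modified} so as to have some property if, for all such $U$ and $\delta$, it has a $(U,\delta)$-modification with that property.
\end{defin}

A $(U,\delta)$-modification $g$ is admissible, with $\Sg_g\subseteq U$ and $g(U)=h(U)$. The definitions are symmetric under passing to the inverse, since $\Sg_{h^{-1}}=h(\Sg_h)$.

\begin{remark}\label{stable}
Suppose that the compact set $\Gamma_h$ lies in an open set $\OO\subseteq X\times Y$. If $U$ and $\delta$ are small enough, then $\Gamma_g\subseteq\OO$ for every $(U,\delta)$-modification $g$. Hence finitely many properties of the form ``$\Gamma_h\subseteq\OO$'' can be achieved one after the other, without losing those already obtained.
\end{remark}

\subsection{Transversality and smoothing results}
A topological submanifold is \emph{locally flat} if, near each of its points, it is a linear subspace in some topological chart. Let $L,N\subseteq Y$ be compact locally flat hypersurfaces without boundary, and let a neighbourhood of $N$ be identified with $N\times\R$, with $N=N\times\{0\}$. We say that $L$ is \emph{vertical} at $y\in L\cap N$ if, near $y$, the set $L\cap N$ is a locally flat surface in $N$ and $L$ coincides with $(L\cap N)\times\R$. We say that $L$ is vertical on a set $C$ if it is so at every point of $L\cap N\cap C$. This is the notion of transversality to the normal bundle $N\times\R$. (The local flatness of $L\cap N$ in $N$ follows in any case from the product structure, by Bing's criterion~\cite{Bi2}.)

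The following is a special case of Quinn's transversality theorem, see~\cite{Qu} and~\cite[Section~9.5]{FQ}.

\begin{theorem}\label{quinn}
Let $C\subseteq D\subseteq Y$ be closed sets, and let $L$ be vertical on $C$. There is an isotopy of $Y$, supported in any prescribed neighbourhood of $\overline{D\setminus C}$, which takes $L$ to a hypersurface that is vertical on $D$.
\end{theorem}

Here and below, isotopies are continuous families of homeomorphisms starting at the identity. We need a version with control on the displacement.

\begin{lemma}\label{smallquinn}
Let $V\Subset Y$ be open, let $L$ be vertical on $\partial V$, and let $\delta>0$. There is a homeomorphism of $Y$, compactly supported in $V$ and moving points by less than $\delta$, which takes $L$ to a hypersurface that is vertical on $\overline V$.
\end{lemma}
\begin{proof}
The points of $L\cap N\cap\overline V$ where $L$ is not vertical form a compact subset of $V$. Let $D\subseteq V$ be a compact neighbourhood of it. Since $\dim Y=4$, we can write $D=D_1\cup\dots\cup D_5$, where each $D_i$ is a finite disjoint union of compact sets of diameter less than $\delta/5$. Set $C_0=\overline V\setminus{\rm Int}(D)$ and $C_i=C_{i-1}\cup D_i$, so that $C_5=\overline V$. We apply Theorem~\ref{quinn} successively to the pairs $C_{i-1}\subseteq C_i$, using a neighbourhood of $D_i$ which is relatively compact in $V$ and whose components have diameter less than $\delta/5$. Each isotopy preserves these components, and so moves points by less than $\delta/5$.
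\end{proof}

We also use the relative forms of the three-dimensional smoothing theorems of Moise, Bing and Munkres, see~\cite{Mo,Bi1,Mu} and~\cite[Essay~V]{KS}.

\begin{theorem}\label{three}
The following statements hold.
\begin{itemize}
\item[(i)] Let $F$ be a locally flat surface which is a closed subset of a smooth $3$-manifold $P$, and is smooth outside a compact set. There is an arbitrarily small, compactly supported isotopy $k_t$ of $P$ such that $k_1(F)$ is smooth.
\item[(ii)] Let $g:P\to P'$ be a homeomorphism of smooth $3$-manifolds, and let $F\subseteq P$ be a closed set such that $F\cap\Sg_g$ is compact. There is an arbitrarily small, compactly supported isotopy $k_t$ of $P'$ such that $F\cap\Sg_{k_1\circ g}=\emptyset$.
\end{itemize}
\end{theorem}

An isotopy $k_t$ of a hypersurface $N$ with a product neighbourhood $N\times\R$ gives a homeomorphism of the ambient manifold, namely $(y,s)\mapsto(k_{\chi(s)}(y),s)$. Here $\chi:\R\to[0,1]$ is continuous, equal to $1$ near $0$, and supported in a very short interval. We call this homeomorphism the \emph{extension} of $k_t$. It preserves $N$, and equals $k_1\times{\rm Id}$ near $N$.

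\subsection{Stein surfaces}
A complex surface is \emph{Stein} if it has a strictly plurisubharmonic exhaustion function. A connected component of a regular closed sublevel set of such a function is called a \emph{compact Stein domain}. We need three facts, which are only used in Lemma~\ref{link}.

\begin{theorem}\label{stein}
The following statements hold.
\begin{itemize}
\item[(i)] Let $H\subseteq\C^2$ be a compact smooth $4$-dimensional handlebody with handles of index at most $2$. There is a compactly supported homeomorphism $h$ of $\C^2$ such that $h({\rm Int}(H))$ is Stein.
\item[(ii)] A smoothly embedded $2$-sphere in a Stein surface, whose real homology class is not zero, has self-intersection number at most $-2$.
\item[(iii)] If an orientable $4$-manifold is obtained by attaching $1$-handles to a compact Stein domain, then its interior is diffeomorphic to a Stein surface.
\end{itemize}
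\end{theorem}

Point~(i) is~\cite[Theorem~1.1]{G2}, see also~\cite{G1}. There $h$ is the end of an isotopy of $\C^2$; by the isotopy extension theorem~\cite{EK}, this can be given compact support without changing it on $H$. Point~(ii) is a consequence of Seiberg--Witten theory, see~\cite{LM,N} and~\cite[Section~2]{G1}. Point~(iii) is due to Eliashberg~\cite{E}, see also~\cite[Section~4]{G1}.

\section{Proof of Theorem~\ref{ThA}}\label{sec:A}

\subsection{Smoothing along the intersection of two hypersurfaces}

\begin{prop}\label{hyper}
Let $M\subseteq X$ and $N\subseteq Y$ be smooth, compact, two-sided hypersurfaces without boundary. Every admissible $h:X\to Y$ can be modified so that $\Gamma_h\cap(M\times N)=\emptyset$.
\end{prop}

\begin{proof}
Fix an open set $U\Subset X$ containing $\Sg_h$, and let $V=h(U)$. We shall compose $h$ with finitely many homeomorphisms, each compactly supported in $U$ or in $V$ and as close to the identity as we wish. By uniform continuity, this gives a $(U,\delta)$-modification for any prescribed $\delta$. After each composition we call the new map $h$ again.

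\step{I}{We can assume that $h(M)$ is vertical on $V$.}
Take an open set $V_1$ with $h(\Sg_h)\subseteq V_1\Subset V$. Take also a smooth vector field, compactly supported in $V$ and transverse to $N$ along $N\cap\overline{V_1}$, and let $\theta_t$ be its flow. The hypersurface $h(M)$ is smooth outside $h(\Sg_h)$. By Sard's lemma, after replacing $h$ with $\theta_t\circ h$ for a suitable small $t$, the hypersurface $h(M)$ is smooth and transverse to $N$ near $h(M)\cap N\cap\partial V_1$, and still $h(\Sg_h)\subseteq V_1$.

With a partition of unity we find a smooth vector field which is transverse to $N$, and tangent to $h(M)$ near $h(M)\cap N\cap\partial V_1$. We use its flow to identify smoothly a neighbourhood of $N$ with $N\times\R$. Then $h(M)$ is vertical on $\partial V_1$. Since $h(M)$ is locally flat, Lemma~\ref{smallquinn} allows us to make it vertical on $V_1$, keeping $h(\Sg_h)\subseteq V_1$. We now replace $V$ with $V_1$ and $U$ with $h^{-1}(V_1)$.

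All later changes are compactly supported in the new $U$ and $V$. Thus it is enough to remove the singular points from $h^{-1}(F)$, where
\[
F=h(M)\cap N\cap V\,.
\]

\step{II}{We can assume that $h(M)$ is smooth near $F$.}
The set $F$ is a locally flat surface, closed in $N\cap V$. At the points of $F$ outside the compact set $h(\Sg_h)$ the hypersurface $h(M)$ is smooth and vertical, so $F$ is smooth there. Theorem~\ref{three}~(i) gives an isotopy $k_t$ of $N\cap V$ such that $k_1(F)$ is smooth, and we compose $h$ with its extension. The new surface $F$ is the image of the old one under $k_1$, and $h(M)$ is still vertical along it. Hence $F$ has an open neighbourhood $P$ in $h(M)\cap V$ which is a smooth hypersurface of $Y$.

\step{III}{We can assume that $h|_M$ is a smooth embedding near $h^{-1}(F)$.}
Identify smoothly a neighbourhood of $M$ with $M\times\R$. The homeomorphism $h^{-1}:P\to h^{-1}(P)\subseteq M$ of smooth $3$-manifolds can be singular only at points of $h(\Sg_h)$, and $F\cap h(\Sg_h)$ is compact. Theorem~\ref{three}~(ii) gives an isotopy $k_t$ of $h^{-1}(P)$ such that $k_1\circ h^{-1}|_P$ is a local diffeomorphism near $F$. Calling $K$ its extension to $X$, we replace $h$ with $h\circ K^{-1}$. This changes neither $h(M)$ nor $F$. Now $h|_M$ is a smooth embedding on an open subset $O$ of $M\cap U$ which contains
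\[
E:=h^{-1}(F)=M\cap h^{-1}(N)\cap U\,.
\]

\step{IV}{Conclusion.}
It remains to smooth $h$ in the direction normal to $M$, which we do by the usual argument for the uniqueness of collars. The set $E\cap\Sg_h$ is compact, so we can take open subsets of $M$ with
\[
E\cap\Sg_h\subseteq O_1\Subset O_2\Subset O_3\Subset O\,.
\]
The set $E'=E\cap\overline{O_2}\setminus O_1$ is compact and does not meet $\Sg_h$. Call $s$ the second coordinate of $M\times\R$. Near $h(\overline{O_3})$ choose a smooth vector field which is transverse to $h(O)$, points into $h(\{s>0\})$, and equals $h_*\partial_s$ near $h(E')$. Let $c(x,s)$ be the position at time $s$ of its integral curve starting at $h(x,0)$. For $a$ small, $c$ is a smooth embedding of $O_3\times(-a,a)$ into $V$. The open embedding $e=h^{-1}\circ c$ takes values in $M\times\R$, preserves the sign of $s$, and is the identity on $O_3\times\{0\}$ and on a neighbourhood of $E'$ in $X$.

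Let $e_+$ be the open embedding of $O_3\times(-a,a)$ which equals $e$ for $s\geq0$ and the identity for $s\leq0$. Take a continuous $\zeta:M\to[0,1]$, supported in $O_2$ and equal to $1$ on $\overline{O_1}$. For $0<r<a$ set
\[
\tau(x,s)=\Big(x,\ s-\tfrac12\,\zeta(x)\max\{r-|s|,0\}\Big)\,.
\]
This is a homeomorphism supported in $T=\supp\zeta\times[-r,r]$. Extending $\tau$ and $e_+\circ\tau^{-1}\circ e_+^{-1}$ by the identity, we define
\[
K_+=\big(e_+\circ\tau^{-1}\circ e_+^{-1}\big)\circ\tau\,.
\]
It is a homeomorphism of $X$ supported in $T\cup e_+(T)\subseteq U$, and it tends uniformly to the identity as $r\to0$.

The map $\tau$ sends into $\{s\leq0\}$ both the set $\{s\leq0\}$ and a neighbourhood of $\overline{O_1}$ in $X$. Therefore $K_+$ is the identity on $\{s\leq0\}$, and $K_+=e_+$ near $\overline{O_1}$. For $r$ small $K_+$ is the identity near $E'$, because $e_+$ is the identity on a fixed neighbourhood of $E'$. It is also the identity near $M\setminus O_2$, because $T\cup e_+(T)$ meets $M$ only in $\supp\zeta$.

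Define $K_-$ in the same way, exchanging the two sides of $M$. The map $g=h\circ K_+\circ K_-$ coincides with $h$ on $M$, so $M\cap g^{-1}(N)\cap U=E$. It coincides with $h\circ e=c$ near $\overline{O_1}$, and with $h$ near $E\setminus O_1$. Hence no point of $E$ is singular for $g$.
\end{proof}

\subsection{The two families of balls}

\begin{defin}[Family of balls]
A \emph{family of balls} in $X$ is a finite collection of smooth embeddings $\theta_i:\overline{B_2}\to X$ with pairwise disjoint images. The images are called its \emph{balls}, and the open set $\bigcup_i\theta_i(B_1)$ is called its \emph{core}.
\end{defin}

\begin{prop}\label{balls}
Let $h:X\to Y$ be admissible, $U\supseteq\Sg_h$ open and $\delta>0$. There are a $(U,\delta)$-modification $g$ of $h$, a family of balls in $U$ with core $A$, and a family of balls in $h(U)$ with core $A'$, such that all the balls have diameter less than $\delta$ and
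\begin{equation}\label{cover}
\Gamma_g\subseteq(A\times Y)\cup(X\times A')\,.
\end{equation}
\end{prop}
\begin{proof}
Take an open set $U'$ with $\Sg_h\subseteq U'\Subset U$. Choose a smooth triangulation of $X$ so fine that the finitely many $4$-simplices meeting $\overline{U'}$ lie in $U$ and have diameter less than $\delta$. Call $\mathcal G$ the union of their boundaries. Do the same in $Y$ with $h(U')\Subset h(U)$, obtaining a set $\mathcal G'$.

Every smooth $3$-simplex lies in the boundary of a smooth $4$-ball: in a chart in which the simplex is flat, take a thin smooth convex body having it in a flat face. So $\mathcal G$ and $\mathcal G'$ are covered by finitely many smooth two-sided spheres $M_i$ and $N_j$. We apply Proposition~\ref{hyper} to all the pairs $(M_i,N_j)$ in turn. By Remark~\ref{stable}, we obtain a $(U',\delta)$-modification $g$ with $\Gamma_g\cap(\mathcal G\times\mathcal G')=\emptyset$.

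Since $\Gamma_g\subseteq U'\times h(U')$, for each $(x,y)\in\Gamma_g$ at least one of the points $x$ and $y$ is interior to one of the chosen $4$-simplices. Identify the interior of each of these simplices with $\R^4$ by a diffeomorphism, and take in it the ball $\overline{B_{2R}}$, with core $B_R$. As $\Gamma_g$ is compact, \eqref{cover} holds for $R$ large.
\end{proof}

The next lemma will be responsible for point~(iii) of Theorem~\ref{ThA}.

\begin{lemma}\label{thin}
Let $\eta>0$. Every admissible $h:X\to Y$ can be modified so that $|\Sg_h|<\eta$ and $|h(\Sg_h)|<\eta$.
\end{lemma}
\begin{proof}
The first inequality means that $\Gamma_h\subseteq O\times Y$ for some open set $O$ with $|O|<\eta$. By Remark~\ref{stable} and by symmetry, it is enough to achieve this one.

Given $U$, take $U'$ and a fine triangulation of $X$ as in the previous proof. For each $4$-simplex $\sigma$ meeting $\overline{U'}$, let $M_\sigma$ be the boundary of a smooth ball in the interior of $\sigma$. Let $N_\sigma$ be the boundary of a small smooth closed ball of $Y$ which contains one point of $h(M_\sigma)$ in its interior and misses another one. As $M_\sigma$ is connected, $g(M_\sigma)$ meets $N_\sigma$ for every $g$ close enough to $h$. Proposition~\ref{hyper} therefore gives a modification $g$, arbitrarily close to $h$, such that $\Sg_g\subseteq U'$ and the interior of each $\sigma$ contains a small ball disjoint from $\Sg_g$.

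Choose a compact subset $C$ of the union of these interiors with $|\bigcup\sigma\setminus C|<\eta$. There is a diffeomorphism $\Theta$, compactly supported in the interiors of the simplices $\sigma$, which maps $C$ into the small balls. Then $\Sg_{g\circ\Theta}=\Theta^{-1}(\Sg_g)\subseteq\bigcup\sigma\setminus C$. Finally, $d(g\circ\Theta,h)$ is as small as we wish if the mesh of the triangulation and $d(g,h)$ are small enough.
\end{proof}

\subsection{The shrinking maps}
For a diffeomorphism $\Psi$ we set
\[
w_p(\Psi)=|(D\Psi)^{-1}|^p\,J\Psi\,,
\]
so that, by the chain rule and a change of variables,
\begin{equation}\label{change}
\int_{\Psi(E)}|D(f\circ\Psi^{-1})|^p\leq\int_E|Df|^p\,w_p(\Psi)
\end{equation}
whenever $f$ is smooth near $E$.

\begin{lemma}\label{shrink}
Consider a family of balls in $X$, with union $B$ and core $A$. There are a constant $L\geq1$ and diffeomorphisms $\Psi^\eps$ of $X$, for $0<\eps<1$, which map each ball onto itself, are the identity outside $B$, and satisfy for every $3\leq p<4$
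\begin{gather}
|D\Psi^\eps|\leq L\ \text{ on }X\,,\qquad |D\Psi^\eps|\leq L\eps\ \text{ on }A\,,\label{s1}\\
w_p(\Psi^\eps)\leq L\eps^{3-p}\ \text{ on }X\,,\qquad w_p(\Psi^\eps)\leq L\eps^{4-p}\ \text{ on }A\,,\label{s2}\\
\int_B w_p(\Psi^\eps)\leq\frac L{4-p}\,.\label{s3}
\end{gather}
Moreover, $\Psi^\eps(A)$ is a finite union of sets whose diameters add up to at most $L\eps$.
\end{lemma}
\begin{proof}
The embeddings $\theta_i$ change all these quantities by bounded factors, so it is enough to consider the Euclidean ball $\overline{B_2}$. Fix a smooth nondecreasing function $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[3/2,\infty)$. Set $\lambda=\eps+(1-\eps)\chi$ and $\Psi^\eps(x)=\lambda(|x|)\,x$. This is a diffeomorphism, equal to $\eps x$ on $B_1$. Writing $r=|x|$, the singular values of $D\Psi^\eps$ are $\lambda,\lambda,\lambda$ and $\lambda+r\lambda'$, and
\[
\eps\leq\lambda\leq\lambda+r\lambda'\leq C
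\]
with $C$ independent of $\eps$. Hence $w_p(\Psi^\eps)=\lambda^{3-p}(\lambda+r\lambda')$. This gives~\eqref{s1}, \eqref{s2} and the last claim. Finally,
\[
\int_{B_2}w_p(\Psi^\eps)\leq C\int_0^2\big(\lambda^{4-p}+2\lambda^{3-p}\lambda'\big)\,dr\leq C\Big(2+\frac2{4-p}\Big)\leq\frac{4C}{4-p}\,.\qedhere
\]
\end{proof}

The bound~\eqref{s3} does not depend on $\eps$. This is the point where $p<4$ is essential.

\subsection{Proof of Theorem~\ref{ThA}}
We first make all the topological choices, and only afterwards choose the shrinking factors.

\begin{proof}[Proof of Theorem~\ref{ThA}]
We divide the proof into four steps.

\step{I}{Definition of the homeomorphisms $h_k$ and of the balls.}
Let $h_0=h$, take an open set $U_0$ with $\Sg_h\subseteq U_0\Subset U$, set $V_0=h(U_0)$, and let $\delta_1>0$ be small. Let $k\geq1$, and suppose that we have defined $h_{k-1}$, an open set $U_{k-1}\supseteq\Sg_{h_{k-1}}$, its image $V_{k-1}=h_{k-1}(U_{k-1})$, and $\delta_k$.

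Proposition~\ref{balls} gives families of balls of diameter less than $\delta_k$ in $U_{k-1}$ and in $V_{k-1}$, with cores $A_k$ and $A_k'$, and a $(U_{k-1},\delta_k)$-modification $h_k$ of $h_{k-1}$ such that
\[
\Gamma_{h_k}\subseteq\OO_k:=(A_k\times Y)\cup(X\times A_k')\,.
\]
Let $L_k$ be a constant for which Lemma~\ref{shrink} holds for both families, and set $\Lambda_k=L_1\cdots L_k$. By Lemma~\ref{thin} and Remark~\ref{stable} we can further modify $h_k$, keeping the same balls and the above properties, so that $\Sg_{h_k}$ and its image have arbitrarily small measure. We can then choose an open set $U_k$, with $\Sg_{h_k}\subseteq U_k\Subset U_{k-1}$, such that the graph of $h_k$ over $\overline{U_k}$ lies in $\OO_k$ and, with $V_k=h_k(U_k)$,
\begin{equation}\label{meas}
|U_k|+|V_k|\leq2^{-k}\Lambda_k^{-4}\,.
\end{equation}
Finally we choose $\delta_{k+1}\leq\min\{\delta_k/2,\,2^{-k}\Lambda_k^{-1}\}$ so small that
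\begin{equation}\label{margin}
x_0\in U_k,\quad\dist(x,x_0)\leq4\delta_{k+1},\quad\dist(y,h_k(x_0))\leq4\delta_{k+1}\quad\Longrightarrow\quad(x,y)\in\OO_k\,.
\end{equation}

Notice that $\sum_{j>k}\delta_j\leq2\delta_{k+1}$, and that all the changes take place in the compact sets $\overline{U_0}$ and $\overline{V_0}$. Hence $h_k$ and $h_k^{-1}$ converge uniformly to a homeomorphism $h_\infty$ and to its inverse. We have $d(h_\infty,h_k)\leq2\delta_{k+1}$, and $h_\infty=h_k$ outside $U_k$.

\step{II}{Definition of $u$, and proof of~(i) and~(iii).}
Let $\eps_k\in(0,1)$ be, for the moment, an arbitrary sequence. Let $\Psi_k$ and $\Phi_k$ be the diffeomorphisms of $X$ and $Y$ given by Lemma~\ref{shrink} for the two families of generation $k$, both with parameter $\eps_k$. Set
\[
\alpha_k=\Psi_1\circ\dots\circ\Psi_k\,,\qquad\beta_k=\Phi_1\circ\dots\circ\Phi_k\,,
\]
with $\alpha_0$ and $\beta_0$ equal to the identity. The map $\alpha_k$ is $\Lambda_k$-Lipschitz by~\eqref{s1}, and $\Psi_{k+1}$ moves points by less than $\delta_{k+1}$. So $\dist(\alpha_{k+1},\alpha_k)\leq2^{-k}$ for $k\geq 1$, and $\alpha_k$ converges uniformly to a continuous map $\alpha$. This map is the identity outside $U_0$, and it is onto by compactness.

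For every $k$, the map
\[
\alpha_k^{-1}\circ\alpha=\lim_{j\to\infty}\Psi_{k+1}\circ\dots\circ\Psi_j
\]
is the identity outside $U_k$ and moves points by at most $2\delta_{k+1}$. In particular, $\alpha(x)=\alpha(x')$ implies $\dist(x,x')\leq4\delta_{k+1}$ for all $k$. Thus $\alpha$ is injective, hence a homeomorphism. The same holds for $\beta=\lim\beta_k$, with $V_k$ in place of $U_k$. We define
\[
u=\beta\circ h_\infty\circ\alpha^{-1}\,.
\]
Then $u=h$ outside $U_0$. The maps $\alpha$ and $\beta$ move points by at most $2\delta_1$, and $d(h_\infty,h)\leq2\delta_1$. So~(i) holds if $\delta_1$ is small enough in terms of $\delta$ and of the moduli of continuity of $h$ on $\overline{U_0}$ and of $h^{-1}$ on $\overline{V_0}$.

Consider now the homeomorphisms
\[
v_k=\beta_k^{-1}\circ u\circ\alpha_k=(\beta_k^{-1}\circ\beta)\circ h_\infty\circ(\alpha_k^{-1}\circ\alpha)^{-1}\,.
\]
Clearly $v_k=h_k$ outside $U_k$. Every $x\in U_k$ has the form $\alpha_k^{-1}(\alpha(x_0))$ with $x_0\in U_k$, and then $\dist(x,x_0)\leq2\delta_{k+1}$ and $\dist(v_k(x),h_k(x_0))\leq4\delta_{k+1}$. By~\eqref{margin}, for every $k\geq1$,
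\begin{equation}\label{alt}
x\in U_k\quad\Longrightarrow\quad x\in A_k\ \text{ or }\ v_k(x)\in A_k'\,.
\end{equation}

Set $\Omega_k=\alpha(U_k)=\alpha_k(U_k)$, so that $u(\Omega_k)=\beta_k(V_k)$. Since $\Omega_{k+1}\Subset\Omega_k$, the set $Z=\bigcap_k\Omega_k$ is compact. Outside $\overline{\Omega_k}$ the map $u=\beta_k\circ h_k\circ\alpha_k^{-1}$ is a local diffeomorphism, hence $\Sg_u\subseteq Z$. By~\eqref{meas} we have $|\Omega_k|+|u(\Omega_k)|\leq2^{-k}$, and~(iii) follows.

\step{III}{Choice of $\eps_k$ and integrability of the derivatives.}
Fix $k\geq1$ and write $p=p_k=4-1/k$. We estimate the energy of $u$ on $\Omega_k\setminus\Omega_{k+1}=\alpha_k(R_k)$, where
\[
R_k=\Psi_{k+1}(U_k\setminus U_{k+1})\subseteq U_k\,.
\]
On $R_k$ we have $v_k=\Phi_{k+1}\circ h_{k+1}\circ\Psi_{k+1}^{-1}$. Both sides are smooth near $R_k$, so their derivatives agree almost everywhere on it. Let $H_k$ be a bound for $|Dh_{k+1}|$ on the compact set $\overline{U_k}\setminus U_{k+1}$, which does not meet $\Sg_{h_{k+1}}$. By~\eqref{change}, \eqref{s1} and~\eqref{s3},
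\begin{equation}\label{inner}
\int_{R_k}|Dv_k|^p\leq(L_{k+1}H_k)^p\int_{U_k}w_p(\Psi_{k+1})\leq(L_{k+1}H_k)^p\big(|U_k|+kL_{k+1}\big)=:C_k\,.
\end{equation}
The constant $C_k$ was determined in Step~I, and does not depend on any of the $\eps_j$.

Next, we claim that
\begin{equation}\label{gain}
|D\Phi_k(v_k(x))|^p\,w_p(\Psi_k)(x)\leq L_k^{p+1}\eps_k^{4-p}\qquad\text{for every }x\in U_k\,.
\end{equation}
If $x\in A_k$, this follows from the first bound in~\eqref{s1} and the second one in~\eqref{s2}. Otherwise $v_k(x)\in A_k'$ by~\eqref{alt}, and the other two bounds show that the left hand side is at most $(L_k\eps_k)^pL_k\eps_k^{3-p}=L_k^{p+1}\eps_k^3$. This proves~\eqref{gain}.

Since $u=\beta_{k-1}\circ\Phi_k\circ v_k\circ\Psi_k^{-1}\circ\alpha_{k-1}^{-1}$, from~\eqref{change}, \eqref{inner} and~\eqref{gain} we get
\[
\int_{\Omega_k\setminus\Omega_{k+1}}|Du|^p\leq\Big(\sup_Y|D\beta_{k-1}|^p\ \sup_X w_p(\alpha_{k-1})\ L_k^{p+1}\,C_k\Big)\,\eps_k^{1/k}\,.
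\]
The quantity in brackets is finite, and depends only on the data of Step~I and on $\eps_1,\dots,\eps_{k-1}$. All the properties that we used, in particular~\eqref{alt}, are symmetric in $X$ and $Y$, so an estimate of the same form holds for $u^{-1}$. We can therefore choose $\eps_1,\eps_2,\dots$ recursively so that
\begin{equation}\label{choice}
\int_{\Omega_k\setminus\Omega_{k+1}}|Du|^{p_k}+\int_{u(\Omega_k\setminus\Omega_{k+1})}|Du^{-1}|^{p_k}\leq2^{-k}\,,\qquad\Lambda_k\eps_k\leq2^{-k}\,.
\end{equation}
Given $q<4$, we have $t^q\leq1+t^{p_k}$ for all $t\geq0$ and all but finitely many $k$. Moreover, $Du$ is bounded on compact subsets of $X\setminus Z$. Hence the classical derivative $Du$, which is defined on $X\setminus Z$, belongs to $L^q_{\rm loc}(X)$. Likewise, $Du^{-1}\in L^q_{\rm loc}(Y)$.

\step{IV}{Proof of~(ii).}
We still have to show that $u$ is absolutely continuous on almost every line. Set
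\[
Z_1=\bigcap_{m\geq1}\bigcup_{k\geq m}\alpha_k(A_k)\subseteq X\,,\qquad Z_2=\bigcap_{m\geq1}\bigcup_{k\geq m}\beta_k(A_k')\subseteq Y\,.
\]
By the last claim of Lemma~\ref{shrink} and by~\eqref{choice}, each of the sets $\alpha_k(A_k)$ and $\beta_k(A_k')$ is a union of sets whose diameters add up to at most $\Lambda_k\eps_k\leq2^{-k}$. Thus $\HH^1(Z_1)=\HH^1(Z_2)=0$. If $z\in Z$, then~\eqref{alt} shows that for every $k$ either $z\in\alpha_k(A_k)$ or $u(z)\in\beta_k(A_k')$. One of the two cases occurs infinitely often, so
\begin{equation}\label{split}
z\in Z\quad\Longrightarrow\quad z\in Z_1\ \text{ or }\ u(z)\in Z_2\,.
\end{equation}

Let us work in a small coordinate cube of $X$ which is mapped into a chart of $Y$, and let $f$ be a component of $u$. Almost every segment $I$ parallel to a given axis misses $Z_1$, meets $Z$ in a set of zero length, and satisfies $\int_{I\setminus Z}|Df|\,d\HH^1<\infty$. For such a segment, $f(I\cap Z)\subseteq\R$ has measure zero by~\eqref{split}. The function $f$ is continuous on $I$, and smooth on the relatively open set $I\setminus Z$. So, for every subsegment $J=[a,b]$ of $I$,
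\[
|f(b)-f(a)|\leq|f(J)|=|f(J\setminus Z)|\leq\int_{J\setminus Z}|Df|\,d\HH^1\,.
\]
Hence $f$ is absolutely continuous on $I$. With Step~III, this proves that $u\in W^{1,q}_{\rm loc}$ for every $q<4$. As~\eqref{split} is symmetric, the same argument applies to $u^{-1}$.
\end{proof}

\section{Proof of Theorems~\ref{ThB} and~\ref{ThC}}\label{sec:B}

\subsection{An obstruction on spheres}
We identify $\R^4$ with $\C^2$, and a closed tubular neighbourhood of a round $2$-sphere in $\R^4$ with $\Sp^2\times D$, where $D$ is the closed unit disc. If $\varphi:\Sp^2\to\R^4$ is continuous and $\gamma$ is a closed curve disjoint from its image, we denote their linking number by $\lk(\varphi,\gamma)$. It is invariant under homotopies of $\varphi$ which avoid $\gamma$.

We first recast Gompf's example so that the set which a smooth sphere has to avoid is only two-dimensional.

\begin{lemma}\label{link}
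There are a compactly supported homeomorphism $h$ of $\R^4$, a finite union $K\subseteq\R^4$ of smooth closed simplices of dimension at most $2$, and a piecewise smooth closed curve $\gamma$ in $K$, such that
\begin{itemize}
\item[(i)] the restriction of $h$ to $\Sp^2\times\{0\}$ avoids $K$ and has non-zero linking number with $\gamma$;
\item[(ii)] $\lk(\varphi,\gamma)=0$ for every smooth embedding $\varphi:\Sp^2\to\R^4\setminus K$.
\end{itemize}
\end{lemma}
\begin{proof}
The manifold $H=\Sp^2\times D$ consists of a $0$-handle and a $2$-handle. Let $h$ be given by Theorem~\ref{stein}~(i). The sphere $\Sigma=h(\Sp^2\times\{0\})$ generates the second homology of the Stein surface $W=h({\rm Int}(H))$. Take a compact Stein domain $W_0\subseteq W$ containing $\Sigma$ in its interior. Then $[\Sigma]\neq0$ in $H_2(W_0;\R)$.

The sphere $\Sp^4=\R^4\cup\{\infty\}$ is obtained from $W_0$ by attaching handles of index $1$, $2$, $3$ and $4$, in this order. Let $W_1$ be the union of $W_0$ and of the $1$-handles. The inclusion $W_0\subseteq W_1$ induces an isomorphism on $H_2$, and ${\rm Int}(W_1)$ is diffeomorphic to a Stein surface by Theorem~\ref{stein}~(iii).

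Read in the opposite order, the remaining handles build $\Sp^4\setminus{\rm Int}(W_1)$ from handles of index at most $2$. This manifold is therefore a smooth regular neighbourhood of a subcomplex $K$, of dimension at most $2$, of a smooth triangulation (see~\cite{Hi}). Thus $\Sp^4\setminus K$ is $W_1$ with an open collar attached. It is diffeomorphic to a Stein surface, and $[\Sigma]\neq0$ in $H_2(\Sp^4\setminus K;\R)$. Moving $K$ by a diffeomorphism supported near $\infty$, we can assume that $K\subseteq\R^4$.

By Alexander duality, a class in $H_2(\Sp^4\setminus K;\R)$ vanishes if and only if it has zero linking number with all closed edge paths in $K$. This gives a curve $\gamma$ satisfying~(i). A smoothly embedded sphere in $\R^4\setminus K$ has self-intersection number zero. By Theorem~\ref{stein}~(ii) its class in $H_2(\Sp^4\setminus K;\R)$ vanishes, which gives~(ii).
\end{proof}

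\begin{prop}\label{obstr}
Let $K$ and $\gamma$ be as in Lemma~\ref{link}, and let $\varphi:\Sp^2\to\R^4\setminus K$ be continuous with $\lk(\varphi,\gamma)\neq0$. Then no sequence of smooth embeddings $\varphi_j:\Sp^2\to\R^4$ converges to $\varphi$ uniformly, or strongly in $W^{1,2}(\Sp^2;\R^4)$.
\end{prop}
\begin{proof}
Uniform convergence is excluded directly by Lemma~\ref{link}~(ii). Assume then that $\varphi_j\to\varphi$ in $W^{1,2}$. We can suppose that the maps $\varphi_j$ are uniformly bounded. Indeed, we can compose them with a diffeomorphism of $\R^4$ onto a large ball which has bounded derivative and is the identity near $\varphi(\Sp^2)$; this preserves the strong convergence.

Let $\psi_j:\Sp^2\to\R^4$ be smooth maps, not necessarily injective, which converge to $\varphi$ both uniformly and in $W^{1,2}$. Set $3r=\dist(\varphi(\Sp^2),K)$. For $j$ large and every $v\in B_r$, the map $\psi_j+v$ is linearly homotopic to $\varphi$ in $\R^4\setminus K$, so $\lk(\psi_j+v,\gamma)\neq0$. We now discard two small sets of translations $v\in B_r$.

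Let $E_j=\{|\varphi_j-\varphi|\geq r\}\subseteq\Sp^2$. The area of $E_j$ tends to zero, so $\int_{E_j}|D\varphi_j|^2\to0$ by strong convergence. If the image of $\varphi_j+v$ meets $K$, then $v=y-\varphi_j(x)$ for some $y\in K$ and $x\in E_j$. By the area formula, the set of these $v$ has measure at most
\[
\HH^2(K)\int_{E_j}|D\varphi_j|^2\,,
\]
which tends to zero.

Consider next the homotopy $G_j(x,t)=(1-t)\varphi_j(x)+t\psi_j(x)$, with $0\leq t\leq1$. If the image of $G_j+v$ meets $\gamma$, then $v=\gamma(s)-G_j(x,t)$ for some $s$, $x$ and $t$. By the area formula again, the set of these $v$ has measure at most
\[
{\rm length}(\gamma)\int_{\Sp^2}|\varphi_j-\psi_j|\,\big(|D\varphi_j|+|D\psi_j|\big)^2\,.
\]
This also tends to zero, because the first factor in the integral is bounded and tends to zero in measure, while the second one converges in $L^1$.

For $j$ large there is therefore some $v\in B_r$ outside both sets. Then $\varphi_j+v$ is a smooth embedding into $\R^4\setminus K$, and $\lk(\varphi_j+v,\gamma)=\lk(\psi_j+v,\gamma)\neq0$. This contradicts Lemma~\ref{link}~(ii).
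\end{proof}

\subsection{Proof of Theorems~\ref{ThB} and~\ref{ThC}}

\begin{proof}[Proof of Theorem~\ref{ThB}]
Let $h$, $K$ and $\gamma$ be given by Lemma~\ref{link}. After a dilation and a translation of the whole configuration, $\Sp^2\times D$ and the support of $h$ lie in an open set $U\Subset\Q$. Let $u$ be given by Theorem~\ref{ThA} with $X=Y=\R^4$. It is the identity outside $U$, and it satisfies~(i) and~(ii). If $\delta$ is small, there is a small disc $D'\subseteq D$ centred at $0$ such that, for every $y\in D'$, the map $u(\cdot,y):\Sp^2\to\R^4$ avoids $K$ and has non-zero linking number with $\gamma$. So Proposition~\ref{obstr} applies to each of these maps.

Let $u_j:\Q\to\R^4$ be smooth embeddings. Then each $u_j(\cdot,y)$ is a smooth embedding of $\Sp^2$. If $u_j\to u$ strongly in $W^{1,2}_{\rm loc}$, Fubini's theorem gives a subsequence along which $u_j(\cdot,y)\to u(\cdot,y)$ in $W^{1,2}(\Sp^2)$ for almost every $y\in D'$. This contradicts Proposition~\ref{obstr}.

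Suppose instead that $u_j\rightharpoonup u$ in $W^{1,p}_{\rm loc}$ with $p>2$. By the theorems of Rellich and Fubini, along a subsequence $u_j(\cdot,y)\to u(\cdot,y)$ in $L^p(\Sp^2)$ for almost every $y\in D'$. By Fatou's lemma, for almost every $y$ a further subsequence, depending on $y$, is bounded in $W^{1,p}(\Sp^2)$. This space embeds compactly in $C^0(\Sp^2)$, so the subsequence converges uniformly to $u(\cdot,y)$. This again contradicts Proposition~\ref{obstr}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThC}]
The set in question is clearly open in $\Hom^p(\Omega)$. To prove that it is dense, it is enough to show that every $v\in\Diff^p(\Omega)$ lies in its closure. We can assume that $0\in\Omega$. Extend the map $u$ of Theorem~\ref{ThB} by the identity, and set $u_r(x)=r\,u(x/r)$. For $r$ small, $v\circ u_r$ belongs to $\Hom^p(\Omega)$, differs from $v$ only in $r\Q$, and satisfies $\|v\circ u_r-v\|_{W^{1,p}}^p\leq Cr^4$.

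Near the origin, $v$ coincides with a diffeomorphism $\tilde v$ of $\R^4$ which is affine outside a compact set. Suppose that $r$ is small and that some smooth embeddings $w_j$ converge to $v\circ u_r$ in $W^{1,p}$. Then the smooth embeddings $\tilde v^{-1}\circ w_j$ converge to $u_r$ in $W^{1,p}(r\Q)$. After rescaling, this contradicts Theorem~\ref{ThB}~(iii).
\end{proof}

\section{Counterexamples in higher dimension}\label{sec:high}

In this last section we record what classical results give for $n\geq5$. We use the following three facts.
\begin{itemize}
\item[(a)] The Poincar\'e homology sphere $\Sigma$ bounds the smooth $E_8$ plumbing $P$, and also a compact contractible topological $4$-manifold $\Delta$ whose double is homeomorphic to $\Sp^4$. The closed manifold $P\cup_\Sigma\Delta$ has non-zero Kirby--Siebenmann invariant, so its product with $\R^k$ has no smooth structure for any $k$. See~\cite{F}, \cite[Chapters~9 and~10]{FQ} and~\cite{KS}.
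\item[(b)] Let $O$ be an open subset of a manifold and let $C\subseteq O$ be compact. Every embedding of $O$ which is close enough to the inclusion coincides on $C$ with a compactly supported homeomorphism of the manifold~\cite{EK}.
\item[(c)] For $n\neq4$, every homeomorphism between open subsets of $\R^n$ is a uniform limit of locally bi-Lipschitz homeomorphisms~\cite{S,TV}.
\end{itemize}

\begin{prop}
For every $n\geq5$ there are a bounded domain $\Omega\subseteq\R^n$ and a bi-Lipschitz embedding $u:\Omega\to\R^n$ which is not a weak $W^{1,p}$ limit of smooth embeddings for any $p>n-1$.
\end{prop}
\begin{proof}
Let $k=n-4$ and $\Omega_t=\Sigma\times(-t,t)\times(-t,t)^k$. Being the link of the singularity $z_1^2+z_2^3+z_3^5=0$, the manifold $\Sigma$ embeds smoothly in $\R^5$ with trivial normal bundle. So we can regard $\Omega_4$ as a bounded domain of $\R^n$. Write the closed manifold in~(a) as $M=P\cup(\Sigma\times[-4,4])\cup\Delta$. By~(a), $M\setminus P$ is homeomorphic to an open subset of $\R^4$, so there is an open topological embedding $e:(M\setminus P)\times\R^k\to\R^n$.

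We claim that no smooth embedding $g:\Omega_2\to\R^n$ is uniformly very close to $e$. Otherwise, (b) gives a compactly supported homeomorphism $\Theta$ of $\Omega_4$ such that $e\circ\Theta=g$ on $\Omega_1$. Extend $\Theta$ by the identity. Then $e\circ\Theta$ is a chart on the first of the two open sets
\[
\big((\Sigma\times(-1,4])\cup\Delta\big)\times(-1,1)^k\,,\qquad\big(P\cup(\Sigma\times[-4,1))\big)\times(-1,1)^k\,.
\]
The second one has its product smooth structure, and the two structures agree on the intersection $\Omega_1$, because $g$ is a smooth embedding. This makes $M\times(-1,1)^k$ a smooth manifold, against~(a).

By the claim and by~(c), there is a locally bi-Lipschitz embedding $u$ of $\Omega_4$ which is not a uniform limit of smooth embeddings on $\Omega_2$. It is bi-Lipschitz on $\Omega=\Omega_3$.

Suppose that some smooth embeddings $u_j$ converge weakly to $u$ in $W^{1,p}(\Omega)$, with $p>n-1$. By the slicing argument in the proof of Theorem~\ref{ThB}, we can cover $\overline{\Omega_2}$ with finitely many arbitrarily small balls on whose boundaries a subsequence converges uniformly. An embedding maps a ball into the convex hull of the image of its boundary. As $u$ is uniformly continuous, it follows that some $u_j$ is arbitrarily close to $u$, uniformly on $\Omega_2$. This is a contradiction.
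\end{proof}

\end{document}
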